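\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathbf}
\newcommand{\mb}{\mathbb}
\newcommand{\AM}{\mathfrak A}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\An}{An}
\DeclareMathOperator{\Int}{int}

\title[Equidistribution of individual minimal hypersurfaces]{Equidistribution of individual minimal hypersurfaces and their free boundaries for generic metrics}
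\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a $C^\infty$-generic metric on a compact connected manifold $M^{n+1}$, $3\le n+1\le 7$, we find connected, properly embedded free boundary minimal hypersurfaces $\Sigma_k$ such that $\Sigma_k$ equidistributes in $M$ and $\partial\Sigma_k$ equidistributes in $\partial M$. No average over $k$ is taken. The boundary of $M$ may be empty.
\end{abstract}
\maketitle

\section{Introduction}

The min-max theory of Almgren \cite{Alm62,Alm65}, Pitts \cite{Pit} and Schoen--Simon \cite{SS} produces a smooth embedded minimal hypersurface in every closed Riemannian manifold of dimension $3\le n+1\le 7$. Li and Zhou \cite{LZ} extended it to compact manifolds with boundary, where the hypersurface meets $\partial M$ orthogonally along its own, possibly empty, boundary. When the metric is generic, the union of these hypersurfaces is dense in $M$, by Irie--Marques--Neves \cite{IMN} and Guang--Li--Wang--Zhou \cite{GLWZ}. Z.~Wang \cite{Wan19} proved that the union of their boundaries is dense in $\partial M$. These results concern infinitely many hypersurfaces taken together, which suggests the following question.

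\begin{question}\label{ques}
For a generic metric, can a single connected minimal hypersurface be spread almost uniformly over $M$, with its free boundary spread almost uniformly over $\partial M$?
\end{question}

For generic metrics on closed manifolds, Marques, Neves and Song \cite{MNS} found a sequence $\Sigma_j$ such that the sums $\Sigma_1+\dots+\Sigma_q$ equidistribute as $q\to\infty$. They asked for conditions under which the normalized area measures of the individual $\Sigma_j$ converge to the normalized volume.

In this paper we answer Question \ref{ques} affirmatively.

\begin{theorem}\label{thm:main}
Let $(M^{n+1},\partial M)$ be a compact connected manifold with possibly empty boundary, $3\le n+1\le 7$. For a $C^\infty$-generic metric $g$, there is a sequence $\Sigma_k$ of compact, connected, properly embedded, non-degenerate free boundary minimal hypersurfaces with the following properties.
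\begin{enumerate}[(i)]
\item For every continuous symmetric $2$-tensor $h$ on $M$,
\[\lim_{k\to\infty}\frac1{\area(\Sigma_k)}\int_{\Sigma_k}\tr_{\Sigma_k}h=\frac n{n+1}\cdot\frac1{\vol(M)}\int_M\tr h .\]
\item For every continuous function $f$ on $\partial M$,
\[\lim_{k\to\infty}\frac1{\area(\Sigma_k)}\int_{\partial\Sigma_k}f=\frac n{n+1}\cdot\frac1{\vol(M)}\int_{\partial M}f .\]
\item The area and the Morse index of $\Sigma_k$ tend to infinity.
\end{enumerate}
\end{theorem}

Taking $h=fg$ in (i) shows that the normalized area measure of $\Sigma_k$ converges to the normalized volume of $M$. If $\partial M\ne\emptyset$, then (ii) shows that the normalized measure of $\partial\Sigma_k$ converges to that of $\partial M$. In particular, every non-empty open subset of $\partial M$ meets $\partial\Sigma_k$ for \emph{all} large $k$, which strengthens the main theorem of \cite{Wan19}. If $\partial M=\emptyset$, then (i) removes the averaging from \cite{MNS}. To our knowledge this is new in the closed case as well.

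One cannot expect every sequence of minimal hypersurfaces with growing area to behave in this way: Song and Zhou \cite{SZ} showed that generically some sequences concentrate along stable hypersurfaces. A different question raised in \cite{MNS}, on equidistribution in the Grassmannian bundle, is the subject of recent work of De Rosa and Halavati \cite{DH} and is not considered here. We also do not remove the genericity assumption. Every metric admits infinitely many free boundary minimal hypersurfaces \cite{Wan24}, but whether one of them must have non-empty boundary, as asked in \cite{Wan19}, is not settled by this paper.

\vspace{0.5em}
Like \cite{IMN,MNS,Wan19}, we combine perturbations of the metric with the Weyl law of Liokumovich, Marques and Neves \cite{LMN}. Along a finite-dimensional family of metrics $g_t$, the normalized $k$-width is almost constant for large $k$. Its gradient measures how far a minimal hypersurface is from being equidistributed. However, an almost constant Lipschitz function need not have a small gradient anywhere. Only a convex combination of its gradients is small, and this is the source of the averaging in \cite{MNS}.

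\vspace{0.5em}
Our idea is to let the metric take part in the min-max procedure. For each varifold we minimize a penalized, normalized area over $t$, and we apply min-max to the resulting nonlocal functional. (Another nonlocal modification of area was used by Mazurowski and Zhou \cite{MZ}.) A critical point is minimal for one metric $g_t$ and satisfies an additional equation in $t$, which says that it is almost equidistributed when $t$ is small. To make $t$ small we use Struwe's monotonicity trick \cite{Str}, together with a Weyl law for sweepouts along which the metric changes from slice to slice. All of these perturbations are supported in the interior of $M$, and (ii) then follows from (i) by the first variation formula. For connectedness we place a stable hypersurface between two components, as in \cite{HM}, and show that such a wall is incompatible with (i).

\section{Preliminaries}

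Throughout, $M$ is as in Theorem \ref{thm:main}, and we regard it as a domain in a closed manifold. A \emph{free boundary minimal hypersurface} is a compact, smoothly embedded $\Sigma\subset M$ with zero mean curvature and $\partial\Sigma\subset\partial M$, which meets $\partial M$ orthogonally along $\partial\Sigma$. Its interior may touch $\partial M$. If it does not, $\Sigma$ is \emph{properly embedded}. We call $\Sigma$ \emph{non-degenerate} if its second variation form on normal vector fields has trivial kernel.

\subsection{Geometric measure theory}
We follow \cite{LZ,GLWZ}. Fix a background metric. It defines the annuli $\An(p;s,r)=\{x\in M:s<\dist(x,p)<r\}$, the mass $\mf M$, the flat norm $\mc F$ and the varifold distance $\mf F$. A varifold $V$ is a finite Radon measure on the bundle of hyperplanes $P\subset T_xM$. Given another metric $g$, we regard $V$ as a varifold in $(M,g)$ by multiplying it by the ratio of the area elements, and we write $\mf M_g(V)$ for its mass there. We say that $V$ is \emph{$g$-stationary} if the first variation of $\mf M_g$ vanishes for all vector fields tangent to $\partial M$. A \emph{smooth minimal varifold} is a non-zero finite sum $\sum m_j|\Sigma_j|$, where the $m_j$ are positive integers and the $\Sigma_j$ are disjoint connected free boundary minimal hypersurfaces.

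Let $\mc Z$ be the component of $0$ in the space $\mc Z_n(M,\partial M;\mb Z_2)$ of relative cycles. The varifold of $\tau\in\mc Z$ is denoted by $|\tau|$, and functions of varifolds are applied to $\tau$ through $|\tau|$. A map into $\mc Z$ is \emph{$\mf F$-continuous} if it is continuous both in the flat and in the varifold topology. Homotopies are taken in the flat topology.

The map $\Omega\mapsto\partial\Omega$, from sets of finite perimeter with the $L^1$ metric to $\mc Z$, is a double cover whose deck transformation is the complement. The class of this cover is the generator $\bar\lambda$ of $H^1(\mc Z;\mb Z_2)$; see \cite[\S2.5]{LMN}. A flat continuous map $\Phi:X\to\mc Z$ on a finite complex is a \emph{$k$-sweepout} if $\Phi^*\bar\lambda^k\ne0$. It has \emph{no concentration of mass} if the mass of $\Phi(x)$ in balls of radius $r$ tends to zero uniformly as $r\to0$. This holds for every $\mf M$-continuous map. The \emph{$k$-width} $\omega_k(M;g)$ is the infimum of $\sup_x\mf M_g(\Phi(x))$ over all $k$-sweepouts with no concentration of mass.

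\begin{definition}\label{def:am}
Let $U\subset M$ be relatively open. The class $\AM_g(U;\epsilon,\delta)$ consists of those $\tau\in\mc Z$ for which every finite sequence $\tau=\tau_0,\dots,\tau_q$ with
\[\spt(\tau_l-\tau)\subset U,\qquad\mc F(\tau_l-\tau_{l-1})\le\delta,\qquad\mf M_g(\tau_l)\le\mf M_g(\tau)+\delta\]
satisfies $\mf M_g(\tau_q)\ge\mf M_g(\tau)-\epsilon$. A varifold $V$ is \emph{almost minimizing} in $U$ for $g$ if $V=\lim|\tau_i|$ with $\tau_i\in\AM_g(U;\epsilon_i,\delta_i)$ and $\epsilon_i,\delta_i\to0$.
\end{definition}

A property holds \emph{in small annuli at $p$} if there is $r(p)>0$ such that it holds in $\An(p;s,r)$ for all $0<s<r\le r(p)$. Being almost minimizing in small annuli does not depend on the background metric.

\subsection{Auxiliary lemmas}
We collect the known results that we use.

\begin{theorem}[Weyl law \cite{LMN}]\label{thm:weyl}
There is $\alpha(n)>0$ such that every compact Riemannian manifold $(M^{n+1},g)$ with possibly empty boundary satisfies
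\[\lim_{k\to\infty}k^{-\frac1{n+1}}\omega_k(M;g)=\alpha(n)\vol(M,g)^{\frac n{n+1}}.\]
\end{theorem}

\begin{lemma}[Interpolation]\label{lem:interp}
Let $g$ be a metric on $M$.
\begin{enumerate}[(a)]
\item For each $k$ there are a cubical subcomplex $X$ of some cube $[0,1]^N$ and an $\mf M$-continuous $k$-sweepout $\Phi:X\to\mc Z$ with $\max\mf M_g(\Phi)\le\omega_k(M;g)+1$.
\item For such a complex $X$, every $\mf F$-continuous map $X\to\mc Z$ is a uniform limit, in the $\mf F$-metric, of $\mf M$-continuous maps homotopic to it.
\item Let $U\Subset U'$ be relatively open, and suppose that $\tau\notin\AM_g(U;\epsilon,\delta)$ for every $\delta>0$. Then for every $\delta>0$ there is an $\mf M$-continuous path $\gamma:[0,1]\to\mc Z$ with $\gamma(0)=\tau$, such that each $\gamma(u)$ can be written as $\tau+\sigma+e$ with
\[\spt\sigma\subset U',\qquad\mf M(e)\le\delta,\qquad\mf M_g(\tau+\sigma)\le\mf M_g(\tau)+\delta,\]
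and with $\mf M_g(\tau+\sigma)\le\mf M_g(\tau)-\epsilon$ when $u=1$.
\end{enumerate}
\end{lemma}

Parts (a) and (b) come from the discretization and interpolation theorems \cite[Theorems 4.12, 4.14]{LZ}, \cite[Theorems 2.10, 2.11]{LMN}; see \cite[Section 4]{GLWZ}. For (c), the interpolation lemma in the appendix of \cite{LZ} (see also \cite[3.8]{Pit}) refines a sequence violating Definition \ref{def:am} to one whose steps are supported in $U'$ and have arbitrarily small mass. The path $\gamma$ is its Almgren extension \cite[Theorem 4.14]{LZ}.

Let $V$ be stationary in $\Int M$. A \emph{replacement} for $V$ in an annulus $A\Subset\Int M$ is a varifold which is stationary in $\Int M$, has the same mass as $V$, agrees with $V$ outside $\overline A$, and is given in $A$ by a smooth embedded stable minimal hypersurface with integer multiplicities.

\begin{theorem}[Regularity]\label{thm:reg}
Let $g$ be a metric on $M$.
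\begin{enumerate}[(a)]
\item Suppose that $V$ is $g$-stationary, and almost minimizing for $g$ in small annuli at every point of a relatively open set $O\subset M$. Then in $O$ it is given by a smooth embedded free boundary minimal hypersurface, possibly touching $\partial M$, with locally constant integer multiplicity.
\item Let $\mc G$ be a class of varifolds stationary in $\Int M$, each $W\in\mc G$ being equipped with a positive function $r_W$ on $\Int M$. Suppose that, in every geodesic annulus with center $x$ and outer radius less than $r_W(x)$, $W$ has a replacement $W'\in\mc G$ with $r_{W'}(x)=r_W(x)$. Then each $W\in\mc G$ is given in $\Int M$ by a smooth embedded minimal hypersurface with locally constant integer multiplicity.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem 5.2]{LZ}. It is stated there for $O=M$, but the proof is local, as was observed and used in \cite{Wan24}. Part (b) is the regularity of varifolds with the good replacement property, which goes back to \cite{Pit,SS}; see \cite[Proposition 6.3]{CD}, \cite{DT} and \cite[Appendix C]{ZZ}.

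\begin{theorem}[Curvature estimate]\label{thm:curv}
Let $g_j\to g$ smoothly and let $B_{2r}(p)\Subset\Int M$. There is a constant $C$ such that every two-sided stable minimal hypersurface for $g_j$, embedded and relatively closed in $B_{2r}(p)$, has second fundamental form bounded by $C$ in $B_{3r/2}(p)$.
\end{theorem}

No area bound is assumed here. The estimate follows by the standard blow-up argument from the stable Bernstein theorem, proved in $\mb R^3$ in \cite{dCP,FCS,Pog} and in $\mb R^4,\mb R^5,\mb R^6,\mb R^7$ in \cite{CL,CLMS,Maz,HLW} respectively. We need it only for the connectedness and the index of $\Sigma_k$.

\section{Min-max with a varying metric}

Let $\mb B\subset\mb R^m$ be the closed unit ball, and let $(g_t)_{t\in\mb B}$ be a smooth family of metrics \emph{which all agree on a fixed neighborhood of $\partial M$}. We write $\mf M_t$ and $\AM_t$ for $\mf M_{g_t}$ and $\AM_{g_t}$, and define the normalized area
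\[\mc A_t(V)=\vol(M,g_t)^{-\frac n{n+1}}\,\mf M_t(V).\]
The goal of this section is the following result, in which the gradient is taken with $V$ fixed.

\begin{proposition}\label{prop:minmax}
For every $\rho>0$ there are $t\in\mb B$ and a smooth minimal varifold $V$ in $(M,g_t)$ such that $|t|<\rho$ and $|\nabla_t\log\mc A_t(V)|<\rho$.
\end{proposition}

\subsection{A Weyl law for varying metrics}
We first show that changing the metric along a sweepout gains nothing to leading order. As in \cite{LMN}, we cut $M$ into almost Euclidean pieces. The additional point is to reassemble them into a fixed domain, continuously in $t$.

\begin{lemma}\label{lem:weyl}
For every $\eta>0$ and all sufficiently large $k$, every $\mf M$-continuous $k$-sweepout $\Phi:X\to\mc Z$ and every continuous map $\mathfrak t:X\to\mb B$ satisfy
\[\max_{x\in X}\mc A_{\mathfrak t(x)}(\Phi(x))\ge(1-\eta)\,\alpha(n)\,k^{\frac1{n+1}}.\]
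\end{lemma}

\begin{proof}
Rescale each $g_t$ to have unit volume, so that $\mc A_t=\mf M_t$. Fix a small $\beta>0$. By Vitali's covering theorem, there are finitely many disjoint small coordinate balls in $\Int M$ which cover all but $\beta$ of the volume for every $t$, and on each of which every $g_t$ is $(1+\beta)$-bi-Lipschitz to its value at the center. Change coordinates in the $i$-th ball by the positive square root of that constant matrix. This gives ellipsoids $D_{i,t}\subset\mb R^{n+1}$ and embeddings $\xi_{i,t}:D_{i,t}\to(M,g_t)$, depending continuously on $t$, which distort lengths by a factor at most $1+\beta$.

Tile $\mb R^{n+1}$ by closed cubes of side $d$. For each $i$ and each cube $Q$ meeting $\bigcup_tD_{i,t}$, consider the box consisting of the points of $Q$ within height
\[\min\{d,\ \dist(Q,\mb R^{n+1}\setminus D_{i,t})\}\]
of its bottom face. This height is continuous in $t$, and $Q\subset D_{i,t}$ whenever it is positive. List these boxes, for all $i$, as $Q_1(t),\dots,Q_J(t)$. If $d$ is small, their total volume is at least $\ell:=1-C(n)\beta$ for every $t$.

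Stack the boxes on top of one another in this order. They then fill the fixed column $T=(0,d)^n\times(0,\ell d^{-n})$. Define $\Psi_t:T\to M$ on each layer of the stack as the translation back to the box, followed by the corresponding $\xi_{i,t}$. This map is defined and injective outside at most $J$ horizontal slices. Hence, for each set $\Omega\subset M$ of finite perimeter,
\begin{equation}\label{eq:per}
\operatorname{Per}(\Psi_t^{-1}\Omega;T)\le(1+\beta)^n\,\mf M_t(\partial\Omega)+Jd^n .
\end{equation}
The map $(t,\Omega)\mapsto\Psi_t^{-1}\Omega$ is continuous in $L^1$. Indeed, $\|u\circ\Psi_t\|_{L^1}\le C\|u\|_{L^1}$ for all $u$, and $t\mapsto u\circ\Psi_t$ is continuous in $L^1$ when $u$ is continuous. The map also commutes with complements.

Choose a smooth compact convex domain $T'\subset T$ of volume at least $\ell-\beta$. Writing $\Phi(x)=\partial\Omega$, let $\Phi'(x)$ be the relative boundary of $T'\cap\Psi_{\mathfrak t(x)}^{-1}\Omega$ in $T'$. This does not depend on the choice of $\Omega$, and it is flat continuous in $x$. The double covers of $X$ induced by $\Phi$ and $\Phi'$ are isomorphic, so $\Phi'$ is a $k$-sweepout of $T'$. The part of $\Phi'(x)$ in a ball of radius $r$ lies in the union of at most $J$ flat discs and the preimages of the parts of $\Phi(x)$ in at most $J$ balls of radius $2r$. Thus $\Phi'$ has no concentration of mass. By \eqref{eq:per},
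\[\omega_k(T')\le(1+\beta)^n\max_x\mc A_{\mathfrak t(x)}(\Phi(x))+Jd^n .\]
Since $T'$, $J$ and $d$ depend only on $\beta$ and the family $g_t$, the lemma follows from Theorem \ref{thm:weyl} for $T'$.
\end{proof}

\subsection{The functional and its critical points}
We have $\mc A_t(V)=\int a_t\,dV$ for a smooth positive function $a_t(x,P)$. Choose $\theta_0\ge1$ so that $t\mapsto\theta_0|t|^2+\log a_t(x,P)$ is convex for all $(x,P)$. For $\theta\in[\theta_0,\theta_0+1]$, set
\[G_\theta(V)=\min_{t\in\mb B}\ e^{\theta|t|^2}\big(1+\mc A_t(V)\big).\]
The function being minimized is strictly convex in $t$, so it has a unique minimizer $t_\theta(V)$. Both $G_\theta(V)$ and $t_\theta(V)$ are therefore continuous in $(\theta,V)$, and the sublevel sets of $G_\theta$ are compact. Using $t=t_\theta(V)$ as a competitor for another varifold $V'$ gives
\begin{equation}\label{eq:concave}
G_\theta(V')-G_\theta(V)\le\kappa\,\big(\mf M_t(V')-\mf M_t(V)\big),\qquad\kappa=e^{\theta|t|^2}\vol(M,g_t)^{-\frac n{n+1}}.
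\end{equation}
The factor $\kappa$ lies between two positive constants. So, to lower $G_\theta$, it is enough to lower the mass of each varifold in its own metric.

\begin{definition}
A varifold $V$ is \emph{weakly almost minimizing} in $U$ for $t$ if $V=\lim|\tau_i|$, where $\tau_i\in\AM_{t_i}(U;\epsilon_i,\delta_i)$, $t_i\to t$ and $\epsilon_i,\delta_i\to0$. It is \emph{$\theta$-critical} if, for $t=t_\theta(V)$, it is $g_t$-stationary and weakly almost minimizing in small annuli at every point of $M$.
\end{definition}

\begin{lemma}\label{lem:reg}
A non-zero $\theta$-critical varifold $V$ is a smooth minimal varifold in $(M,g_t)$, where $t=t_\theta(V)$.
\end{lemma}

\begin{proof}
Let $O$ be an open neighborhood of $\partial M$ on which the metrics agree. Definition \ref{def:am} involves only differences of masses, so $\AM_{t_i}(U;\epsilon,\delta)=\AM_t(U;\epsilon,\delta)$ for $U\subset O$. Thus Theorem \ref{thm:reg}(a) gives regularity in $O$.

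For the interior we verify the hypothesis of Theorem \ref{thm:reg}(b), using $g_t$ as the background metric. Let $\mc G$ consist of the varifolds $W$, stationary in $\Int M$, with the following property. For each $x\in\Int M$ there are a small radius $r=r_W(x)$, sequences $t_i\to t$ and $s_i,\epsilon_i,\delta_i\to0$, and cycles
\[\tau_i\in\AM_{t_i}(\An(x;s_i,r);\epsilon_i,\delta_i)\]
of bounded mass, such that $|\tau_i|\to W$ weakly in the open ball $B_r(x)$. A diagonal argument shows that $V\in\mc G$.

Let $W\in\mc G$, and let $A$ be an annulus centered at $x$ with outer radius less than $r$. Consider the cycles that can be reached from $\tau_i$ by a sequence as in Definition \ref{def:am}, with constant $\delta_i$ and with all differences supported in $\overline A$. Among them, let $\tau_i^*$ have least $\mf M_{t_i}$-mass. For each large $i$ this is the classical construction in one fixed metric; see \cite[3.10]{Pit} and \cite[Proposition 5.3]{LZ}. The cycle $\tau_i^*$ exists, belongs to the same class $\AM_{t_i}$ as $\tau_i$, satisfies
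\[0\le\mf M_{t_i}(\tau_i)-\mf M_{t_i}(\tau_i^*)\le\epsilon_i,\]
and is given in $A$ by a smooth embedded two-sided stable minimal hypersurface for $g_{t_i}$.

A subsequence of $|\tau_i^*|$ converges in $B_r(x)$ to a varifold that agrees with $W$ off $\overline A$. Extend it by $W$ to a varifold $W'$ on $M$. Then $W'$ has the same mass as $W$. By the compactness theorem of \cite{SS}, whose constants are uniform for smoothly converging metrics, $W'$ is given in $A$ by a smooth embedded stable minimal hypersurface with integer multiplicities.

The varifold $W'$ is stationary in $B_r(x)\setminus\{x\}$. Otherwise the flow of some vector field compactly supported there would decrease $\mf M_{t_i}(\tau_i^*)$ monotonically, by an amount independent of large $i$. This contradicts the fact that $\tau_i^*$ lies in the class $\AM_{t_i}$ with $\epsilon_i\to0$. As $W'=W$ off $\overline A$, a partition of unity shows that $W'$ is stationary in $\Int M$.

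Finally, $W'\in\mc G$. At $x$ we use the cycles $\tau_i^*$ and the same radius $r$. At other points of $B_r(x)$ we use the cycles $\tau_i^*$ and a smaller ball. At points outside $B_r(x)$ we use the cycles given for $W$, and a ball disjoint from $\overline A$. Hence Theorem \ref{thm:reg}(b) applies. Since $M$ is compact, $\spt V$ has finitely many components.
\end{proof}

\subsection{Deformation of sweepouts}
The next lemma adapts the tightening and the combinatorial argument of Pitts \cite[Chapter 4]{Pit} to $G_\theta$.

\begin{lemma}\label{lem:deform}
Fix $\theta$ and a cubical complex $X\subset[0,1]^N$. Let $\mc K$ be a compact set of varifolds, none of which is $\theta$-critical. Then there is $\epsilon>0$ with the following property. For every $\mf M$-continuous $\Phi:X\to\mc Z$ and every $\eta>0$, there is a homotopic $\mf M$-continuous map $\Phi^*$ such that
\begin{align*}
G_\theta(\Phi^*(x))&\le G_\theta(\Phi(x))+\eta&&\text{for all }x\in X,\\
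G_\theta(\Phi^*(x))&\le G_\theta(\Phi(x))-\epsilon&&\text{whenever }|\Phi(x)|\in\mc K.
\end{align*}
\end{lemma}

\begin{proof}
We drop the subscript $\theta$. Let $\mc K_0$ be the compact set of those $V\in\mc K$ which are $g_{t(V)}$-stationary. Put $L=3^N$.

\emph{Step 1: choice of annuli.} Let $V\in\mc K_0$. At some point $p$ there are arbitrarily small annuli in which $V$ is not weakly almost minimizing for $t(V)$. Choose $L$ of them, $U_1,\dots,U_L$, and slightly larger annuli $U_l'=\An(p;s_l,r_l)\Supset U_l$, such that $s_l>4r_{l+1}$. The classes $\AM_t(U;\epsilon,\delta)$ grow as $\delta$ decreases. So there is $\epsilon_V>0$ such that $\tau\notin\AM_t(U_l;\epsilon_V,\delta)$ for all $l$ and all $\delta>0$, whenever $\mf F(|\tau|,V)<\epsilon_V$ and $|t-t(V)|<\epsilon_V$.

By compactness of $\mc K_0$ and continuity of $t(\cdot)$, there is $\epsilon_1>0$ such that every cycle $\tau$ with $\mf F(|\tau|,\mc K_0)<3\epsilon_1$ has a family of $L$ concentric annuli as above with
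\begin{equation}\label{eq:notam}
\tau\notin\AM_{t(\tau)}(U_l;\epsilon_1,\delta)\qquad\text{for all }l\text{ and all }\delta>0 .
\end{equation}
If $\mc K_0$ is empty, take $\epsilon_1=1$ and regard the distance to $\mc K_0$ as infinite.

\emph{Step 2: tightening.} The set $\mc K_1=\{V\in\mc K:\mf F(V,\mc K_0)\ge\epsilon_1\}$ is compact. Cover it by finitely many bounded open sets $\mc O_b$, with vector fields $Y_b$ tangent to $\partial M$, such that the first variation of $\mf M_{t(V)}$ at $V$ along $Y_b$ is less than $-1$ for all $V\in\mc O_b$. Choose continuous functions $\varphi_b\ge0$ supported in $\mc O_b$ whose sum $\psi$ is at most $1$ and equals $1$ on $\mc K_1$. Let $V^u$ be the image of $V$ under the time $u$ flow of $\sum_b\varphi_b(V)Y_b$. For $0\le u\le1$,
\[\mf M_{t(V)}(V^u)\le\mf M_{t(V)}(V)-u\psi(V)+Cu^2\psi(V)^2,\qquad\mf F(V^u,V)\le Cu .\]
Fix $u>0$ with $Cu<\frac12\min\{1,\epsilon_1\}$. By \eqref{eq:concave}, the map $V\mapsto V^u$ never increases $G$, and it decreases $G$ on $\mc K_1$ by at least some $\epsilon_2>0$.

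Applying these flows to the slices of $\Phi$ gives a homotopic $\mf F$-continuous map. By Lemma \ref{lem:interp}(b) we obtain a homotopic $\mf M$-continuous map $\Phi_1$ such that
\begin{itemize}
\item $G(\Phi_1(x))\le G(\Phi(x))+\eta/2$ for all $x$;
\item $G(\Phi_1(x))\le G(\Phi(x))-\epsilon_2+\eta/2$ if $|\Phi(x)|\in\mc K_1$;
\item $\mf F(|\Phi_1(x)|,\mc K_0)<2\epsilon_1$ if $|\Phi(x)|\in\mc K\setminus\mc K_1$.
\end{itemize}

\emph{Step 3: deformation in annuli.} Let $0<\delta<\min\{1,\epsilon_1\}$. Subdivide $X$ into cubes of side $d$, so small that
\[\mf M(\Phi_1(x)-\Phi_1(y))<\delta,\qquad|t(\Phi_1(x))-t(\Phi_1(y))|<\delta\qquad\text{if }|x-y|_\infty\le d .\]
Let $x_j$ be the vertices at which $\tau_j:=\Phi_1(x_j)$ satisfies $\mf F(|\tau_j|,\mc K_0)<3\epsilon_1$, and put $t_j=t(\tau_j)$. Two of these vertices are \emph{neighbors} if $|x_j-x_{j'}|_\infty=d$. Each has at most $L-1$ neighbors.

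We select for each $j$ one of its $L$ annuli $U_l'$, so that neighbors receive disjoint annuli. Among the remaining annuli of all undecided vertices, take one with the least outer radius and assign it to its vertex. Since $s_l>4r_{l+1}$, it meets at most one remaining annulus of each undecided neighbor. Delete those annuli and repeat. No vertex loses more than $L-1$ annuli, so every vertex receives one.

By \eqref{eq:notam}, Lemma \ref{lem:interp}(c) gives a path $\gamma_j$ starting at $\tau_j$, for the metric $g_{t_j}$, the selected annulus and the constants $\epsilon_1,\delta$. Choose continuous functions $\chi_j:X\to[0,1]$ with $\chi_j=1$ where $|x-x_j|_\infty\le d/2$ and $\chi_j=0$ where $|x-x_j|_\infty\ge d$. Define
\[\Phi^*(x)=\Phi_1(x)+\sum_j\big(\gamma_j(\chi_j(x))-\tau_j\big).\]
This map is $\mf M$-continuous. Scaling the $\chi_j$ to zero gives a homotopy to $\Phi_1$.

Fix $x$, and write $\tau=\Phi_1(x)$ and $t=t(\tau)$. At most $2^N$ indices have $\chi_j(x)\ne0$, and their vertices are mutual neighbors. For these indices write $\gamma_j(\chi_j(x))=\tau_j+\sigma_j+e_j$ as in Lemma \ref{lem:interp}(c). The $\sigma_j$ have disjoint supports, so their effects on the mass add up. Since $\mf M(\tau-\tau_j)<\delta$ and $|t-t_j|<\delta$,
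\begin{align*}
\mf M_t(\Phi^*(x))-\mf M_t(\tau)&\le\sum_j\big(\mf M_t(\tau+\sigma_j)-\mf M_t(\tau)\big)+C\delta\\
&\le\sum_j\big(\mf M_{t_j}(\tau_j+\sigma_j)-\mf M_{t_j}(\tau_j)\big)+C\delta\\
&\le-\epsilon_1\cdot\#\{j:\chi_j(x)=1\}+C\delta ,
\end{align*}
where the constants do not depend on $x$ or $\delta$.

If $|\Phi(x)|\in\mc K\setminus\mc K_1$, then a vertex within distance $d/2$ of $x$ is one of the $x_j$, and $\chi_j(x)=1$ for that vertex. We may assume that $\eta$ is small, and we take $\delta$ much smaller than $\eta$. The lemma then follows from \eqref{eq:concave} and Step 2, with $\epsilon=\frac12\min\{\epsilon_2,\epsilon_1\inf\kappa\}$.
\end{proof}

\subsection{Existence of an almost equidistributed critical point}

\begin{proof}[Proof of Proposition \ref{prop:minmax}]
Let $0<\rho<1/3$. For each $k$, take the complex $X$ given by Lemma \ref{lem:interp}(a) for $g_0$. Let $\Pi$ be the set of $\mf M$-continuous $k$-sweepouts with domain $X$, and set
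\[\mf L(\theta)=\inf_{\Phi\in\Pi}\max_{x\in X}G_\theta(\Phi(x)).\]
This is a non-decreasing function of $\theta$. Since $G_\theta\le1+\mc A_0$, Theorem \ref{thm:weyl} gives
\[\mf L(\theta_0+1)\le(1+o(1))\,\alpha(n)k^{\frac1{n+1}}\qquad\text{as }k\to\infty.\]
Lemma \ref{lem:weyl}, applied with $\mathfrak t(x)=t_{\theta_0}(\Phi(x))$, gives
\[\mf L(\theta_0)\ge(1-o(1))\,\alpha(n)k^{\frac1{n+1}}.\]
Fix $k$ so large that $\log\mf L(\theta_0+1)-\log\mf L(\theta_0)<\rho^2$ and $\mf L(\theta_0)\ge4e^{\theta_0+1}$. By monotonicity, there is $\theta\in(\theta_0,\theta_0+1)$ at which $\log\mf L$ is differentiable with derivative less than $\rho^2$. Put $\Lambda=\mf L(\theta)$ and
\[\mc K=\{V:\ \Lambda/2\le G_\theta(V)\le2\Lambda,\ \ |t_\theta(V)|\le3\rho\}.\]

\begin{claim}\label{claim:critical}
The compact set $\mc K$ contains a $\theta$-critical varifold.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:critical}]
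Suppose it does not, and let $\epsilon$ be given by Lemma \ref{lem:deform}. Take $s>0$ so small that
\[\mf L(\theta+s)<e^{s\rho^2}\Lambda<\min\{2\Lambda,\Lambda+\epsilon/2\}\]
and that $|t_{\theta+s}-t_\theta|<\rho$ on the compact set $\{G_\theta\le2\Lambda\}$. Choose $\Phi\in\Pi$ with $\max G_{\theta+s}(\Phi)<e^{s\rho^2}\Lambda$. The same bound holds for $G_\theta(\Phi)$.

If a slice $V=|\Phi(x)|$ has $|t_\theta(V)|>3\rho$, then $t'=t_{\theta+s}(V)$ satisfies $|t'|>2\rho$. Therefore
\[G_\theta(V)\le e^{\theta|t'|^2}\big(1+\mc A_{t'}(V)\big)=e^{-s|t'|^2}G_{\theta+s}(V)<e^{-3s\rho^2}\Lambda .\]
So the slices outside $\mc K$ have $G_\theta\le\max\{\frac12,e^{-3s\rho^2}\}\Lambda$, and the slices in $\mc K$ have $G_\theta<\Lambda+\epsilon/2$. For small $\eta$, Lemma \ref{lem:deform} yields $\Phi^*\in\Pi$ with $\max G_\theta(\Phi^*)<\Lambda$. This contradicts the definition of $\Lambda$.
\end{proof}

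Let $V$ be given by Claim \ref{claim:critical}, and let $t=t_\theta(V)$. Then $1+\mc A_t(V)\ge e^{-\theta}\Lambda/2\ge2$, so $V\ne0$. By Lemma \ref{lem:reg}, $V$ is a smooth minimal varifold in $(M,g_t)$. Since $|t|\le3\rho<1$, the minimum defining $G_\theta(V)$ is attained in the interior of $\mb B$. Hence $\nabla_t\mc A_t(V)=-2\theta(1+\mc A_t(V))\,t$, and
\[|\nabla_t\log\mc A_t(V)|\le4\theta|t|\le12(\theta_0+1)\rho .\]
As $\theta_0$ does not depend on $\rho$, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

For a non-zero varifold $V$ in $(M,g)$ and a symmetric $2$-tensor $h$, set
\[\mc D_g(V,h)=\frac1{\mf M_g(V)}\int\tr_Ph\,dV(x,P)-\frac n{n+1}\cdot\frac1{\vol(M,g)}\int_M\tr h ,\]
where everything is computed in the metric $g$. Fix a sequence $h_1,h_2,\dots$ of smooth symmetric $2$-tensors with compact support in $\Int M$, dense in the uniform norm among all such tensors. We call a sequence $(g_j,V_j)$ \emph{equidistributing} if $g_j\to g$ smoothly, $V_j$ is a smooth minimal varifold in $(M,g_j)$, and $\mc D_{g_j}(V_j,h_a)\to0$ for every $a$.

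For such a sequence, $\mc D_{g_j}(V_j,h)\to0$ for every continuous $h$ with compact support in $\Int M$, by density. Taking $h=fg$, with cut-off functions $f$ increasing to $1$, shows that no normalized mass accumulates on $\partial M$. It follows that
\begin{equation}\label{eq:equi}
\mc D_{g_j}(V_j,h)\to0\qquad\text{for every continuous symmetric $2$-tensor $h$ on $M$.}
\end{equation}
In particular, the normalized weights of $V_j$ converge to the normalized volume, and $\spt V_j\to M$ in the Hausdorff distance. Below, all balls are taken with respect to the limit metric $g$, and they are small enough to be smoothly embedded in $\Int M$.

\begin{lemma}\label{lem:wall}
Let $(g_j,V_j)$ be equidistributing and fix a ball $B_{2r}(p)$. For large $j$, there is no connected two-sided stable minimal hypersurface $S_j$ for $g_j$ which is embedded and relatively closed in $B_{2r}(p)$, meets $B_r(p)$, and is either contained in $\spt V_j$ or disjoint from it.
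\end{lemma}

\begin{proof}
Suppose that $S_j$ exists along a subsequence. By Theorem \ref{thm:curv}, after passing to a further subsequence, there are a fixed coordinate cylinder $Q=D\times(-b,b)$ and functions $u_j:D\to(-b/2,b/2)$ whose graphs lie in $S_j$ and which converge in $C^1$ to a function $u$. Let $Q_j^+$ and $Q^+$ be the open parts of $Q$ above the graphs of $u_j$ and $u$.

The graph of $u_j$ is either disjoint from $\spt V_j$ or an open subset of it. In both cases $Q_j^+\cap\spt V_j$ is a union of components of $Q\cap\spt V_j$. So every smooth vector field $Y$ with compact support in $Q$ satisfies
\[\int_{Q_j^+}\dv_PY\,dV_j=0 .\]
Here $\dv_PY=\frac12\tr_P(\mc L_Yg_j)$. Divide by the mass of $V_j$ and apply \eqref{eq:equi}. Since the graph of $u$ has zero volume, we get $\int_{Q^+}\dv Y=0$. This is false if $Y$ has non-zero flux through that graph.
\end{proof}

Let $\mc M$ be the space of smooth metrics on $M$. Let $\mc M_l$ be the set of $g\in\mc M$ that admit a connected, properly embedded, non-degenerate free boundary minimal hypersurface $\Sigma$ with
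\begin{equation}\label{eq:Ml}
|\mc D_g(|\Sigma|,h_a)|<1/l\qquad\text{for }a=1,\dots,l .
\end{equation}

\begin{proposition}\label{prop:dense}
For every $l$, the set $\mc M_l$ is open and dense in $\mc M$.
\end{proposition}

\begin{proof}
By the implicit function theorem (\cite[Theorem 2.1]{Whi}, \cite[Theorem 35]{ACS}), a properly embedded non-degenerate $\Sigma$ persists, and varies continuously, under small changes of the metric. Hence $\mc M_l$ is open. To prove density, fix $g\in\mc M$.

\begin{claim}\label{claim:seq}
There is an equidistributing sequence $(g_j,V_j)$ with $g_j\to g$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:seq}]
Given $j$, consider the family $\hat g_t=g+c\sum_{a\le j}t_ah_a$, where $c>0$ is small enough that these are metrics for $|t|\le1$. They agree near $\partial M$, and
\[\partial_{t_a}\log\mc A_t(V)=\tfrac c2\,\mc D_{\hat g_t}(V,h_a).\]
Proposition \ref{prop:minmax}, with $\rho$ sufficiently small, gives a metric $g_j=\hat g_t$ and a smooth minimal varifold $V_j$ for it, such that $\|g_j-g\|_{C^j}<1/j$ and $|\mc D_{g_j}(V_j,h_a)|<1/j$ for $a\le j$.
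\end{proof}

\begin{claim}\label{claim:connected}
For every compact $K\subset\Int M$ and all large $j$, at most one component of $\spt V_j$ meets $K$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:connected}]
We may assume that $K$ is connected. Suppose that two components meet $K$ along a subsequence, and fix a small $r>0$. For large $j$, the $r/2$-neighborhoods of the components of $\spt V_j$ cover $K$. By connectedness, two of these neighborhoods share a point of $K$. After passing to a subsequence, there is therefore a fixed $p\in K$ such that $B_r(p)$ meets two components of $\spt V_j$.

Put $B=B_{3r}(p)$ and $\Sigma=B\cap\spt V_j$. Each component of $\Sigma$ separates the ball $B$ into two parts. There is an arc in $B_r(p)$ which joins two different components $\Gamma,\Gamma'$ of $\Sigma$ and whose interior misses $\Sigma$. Let $R$ be the component of $B\setminus\Sigma$ containing the interior of this arc. Let $E_1$ be the component of $B\setminus\Gamma$ that does not contain $R$, and put $E_2=E_1\cup\Gamma\cup R$. In $B$, the boundary of $E_1$ is $\Gamma$. The boundary of $E_2$ is a union of other components of $\Sigma$, among them $\Gamma'$.

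Let $E$ minimize the $g_j$-perimeter in $B$ among the sets with $E_1\subset E\subset E_2$ that agree with $E_1$ outside $B_{2r}(p)$. We check that $E$ is locally minimizing in $B_{2r}(p)$ without any constraint. This is clear away from $\partial E_1\cup\partial E_2$. Near a point of $\Gamma$, take a small ball $O\subset E_2$ in which $E_1$ minimizes perimeter. This is possible because $\Gamma$ is smooth and minimal. If $F$ differs from $E$ on a compact subset of $O$, then, with all perimeters taken in $O$,
\[\operatorname{Per}(E)\le\operatorname{Per}(F\cup E_1)\le\operatorname{Per}(F)+\operatorname{Per}(E_1)-\operatorname{Per}(F\cap E_1)\le\operatorname{Per}(F).\]
Near $\partial E_2$ the same argument applies to the complements.

Since $n+1\le7$, the boundary of $E$ in $B_{2r}(p)$ is a smooth embedded two-sided minimal hypersurface. One of its components, $S_j$, meets the closed arc, because the arc runs from $\overline E_1$ to the closure of $B\setminus E_2$. By the strong maximum principle, $S_j$ is either contained in $\Sigma$ or disjoint from it. In either case it can be pushed to at least one side within the constraint. Its second variation is therefore non-negative on test functions of one sign. Replacing a test function by its absolute value does not change the second variation, so $S_j$ is stable. This contradicts Lemma \ref{lem:wall}.
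\end{proof}

By Claim \ref{claim:connected} and \eqref{eq:equi}, one component $\Sigma_j$ of $\spt V_j$ carries, with its multiplicity, a fraction of the mass of $V_j$ that tends to $1$. The multiplicity cancels in $\mc D$, so $(g_j,|\Sigma_j|)$ is equidistributing. Thus there is a metric $g'$, arbitrarily close to $g$, with a connected free boundary minimal hypersurface $\Sigma$ satisfying \eqref{eq:Ml}.

It remains to make $\Sigma$ proper and non-degenerate, which we do as in \cite[Propositions 7.6, 7.7]{GLWZ}. Both perturbations can be taken arbitrarily small, so they preserve \eqref{eq:Ml}.

The touching set $(\Sigma\setminus\partial\Sigma)\cap\partial M$ is compact, because $\Sigma$ is transverse to $\partial M$ along $\partial\Sigma$. Extend $g'$ beyond $\partial M$. Take a vector field which vanishes near $\partial\Sigma$, is a non-negative multiple of the outward normal along $\partial M$, and is non-zero on the touching set. If $F_u$ is its flow, then for small $u>0$ the hypersurface $F_u^{-1}(\Sigma)$ is properly embedded and free boundary minimal in $(M,F_u^*g')$. So we may assume that $\Sigma$ is properly embedded.

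Now let $\phi$ be a smooth function which, near $\Sigma$, equals the squared distance to a slight extension of $\Sigma$. In the metric $e^{2c\phi}g'$, the hypersurface $\Sigma$ is still free boundary minimal, and its second variation form on a normal field $v$ increases by $2nc\int_\Sigma|v|^2$. Since the spectrum is discrete, $\Sigma$ is non-degenerate for all small $c>0$. The resulting metric lies in $\mc M_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:dense}, the set $\bigcap_l\mc M_l$ is residual in $\mc M$. Let $g$ belong to it, and let $\Sigma_k$ be a hypersurface given by $g\in\mc M_k$. The sequence $(g,|\Sigma_k|)$ is equidistributing, so (i) follows from \eqref{eq:equi}.

To prove (ii), let $f$ be smooth and let $\nu$ be the outward unit normal of $\partial M$. Choose a vector field $Y$ on $M$ with $\langle Y,\nu\rangle=f$ on $\partial M$. Since $\Sigma_k$ is minimal and its outward conormal is $\nu$,
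\[\int_{\partial\Sigma_k}f=\int_{\Sigma_k}\dv_{\Sigma_k}Y=\int_{\Sigma_k}\tr_{\Sigma_k}h,\qquad h=\tfrac12\mc L_Yg .\]
Moreover $\int_M\tr h=\int_M\dv Y=\int_{\partial M}f$. So (ii) for smooth $f$ follows from (i). The case $f=1$ bounds the total masses of the measures in (ii), and the general case follows by approximation.

To prove (iii), take a small $r>0$ and at least $c\,r^{-(n+1)}$ disjoint balls $B_{2r}(p_i)$ in a fixed compact subset of $\Int M$, where $c>0$ does not depend on $r$. For large $k$, $\Sigma_k$ meets every $B_r(p_i)$. The monotonicity formula then gives $\area(\Sigma_k)\ge c'/r$. Also, $\Sigma_k\cap B_{2r}(p_i)$ is two-sided, so by Lemma \ref{lem:wall} it is unstable for large $k$. Hence the index of $\Sigma_k$ is at least the number of balls. Since $r$ is arbitrary, both the area and the index tend to infinity.
\end{proof}

\end{document}
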